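\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{A Hajnal--Szemer\'edi theorem for polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a nonzero polynomial in $n=rk$ variables over a field of
characteristic zero, of degree less than $k$ in each variable. We prove
that $f$ is nonzero at some point whose coordinates take $k$ distinct
values, exactly $r$ times each. The special case of graph polynomials is
the Hajnal--Szemer\'edi theorem on perfect $K_r$-packings, which thus
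receives an algebraic proof. Other choices of $f$ give a common
generalization of this theorem and Hall's theorem, an extension to
representable matroids, a local lemma for perfect $K_r$-packings, and
counting and random versions. None of these results needs $n$ to be large
compared with~$r$.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

A \emph{perfect $H$-packing} in a graph $G$ is a family of copies of $H$
whose vertex sets partition $V(G)$. The basic result on such packings is
the theorem of Hajnal and Szemer\'edi~\cite{HSz}: if $r$ divides the order
$n$ of $G$ and $\delta(G)\ge(1-1/r)n$, then $G$ has a perfect
$K_r$-packing. After work of Alon and Yuster~\cite{AY} and of Koml\'os,
S\'ark\"ozy and Szemer\'edi~\cite{KSSz}, the corresponding threshold for an
arbitrary graph $H$ was found up to an additive constant by K\"uhn and
Osthus~\cite{KO}. Cooley, K\"uhn and Osthus~\cite{CKO} found its exact
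value for large $n$ when $H$ is a complete graph minus an edge.

The Hajnal--Szemer\'edi theorem itself now has short proofs, by Kierstead
and Kostochka~\cite{KK} and, very recently, by DeBiasio~\cite{DeB}. The
first is a recolouring argument and the second splits the graph along an
optimal cut. However, one often wants a packing with additional
properties, or many packings. Results of this type are usually obtained by
the regularity or absorbing methods, and so require $n$ to be much larger
than~$r$.

We show that the theorem is a special case of a statement about arbitrary
polynomials. Given a field $\F$, call a point $x\in\F^n$
\emph{$k$-equitable} if there are distinct $t_1,\dots,t_k\in\F$ such that
every coordinate of $x$ is one of the $t_j$, and every $t_j$ occurs
$\lfloor n/k\rfloor$ or $\lceil n/k\rceil$ times.

\begin{thm}\label{main}
Let $n,k\ge1$ and let $\F$ be a field of characteristic zero. Suppose that
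$f\in\F[x_1,\dots,x_n]$ is nonzero and has degree less than $k$ in each
variable. Then $f(x)\neq0$ for some $k$-equitable point $x\in\F^n$.
\end{thm}

To recover the Hajnal--Szemer\'edi theorem, put $k:=n/r$ and consider
\begin{equation}\label{fG}
f_G:=\prod_{u<v,\ uv\notin E(G)}(x_u-x_v),
\end{equation}
the graph polynomial of the complement of~$G$. Its degree in $x_v$ is
$n-1-d_G(v)$, which is less than $k$ precisely when $d_G(v)\ge(1-1/r)n$.
If $f_G(x)\ne0$ and $x$ is $k$-equitable, then the $k$ sets on which $x$
is constant form a perfect $K_r$-packing.

A polynomial as in Theorem~\ref{main} cannot vanish on a whole grid
$\{t_1,\dots,t_k\}^n$. This elementary fact underlies the work of Alon and
Tarsi~\cite{AT} and the Combinatorial Nullstellensatz~\cite{Alon}, but it
gives no control over how often each value is used. Theorem~\ref{main}
provides this control. Its degree bound is sharp in a strong sense:
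allowing degree $k$ in just two of the variables makes it false
(Proposition~\ref{sharp}). Two special cases belong to older subjects, and
we claim no novelty for them. The case $k=2$ amounts to Gottlieb's
theorem~\cite{Gott} on inclusion matrices. The case of symmetric $f$
concerns the equations satisfied by powers of binary forms, a topic going
back to Hilbert (see~\cite{AC}).

The advantage of Theorem~\ref{main} is that $f$ need not come from a graph.
Our first application is an exact result in which many vertices may have
degree far below the Hajnal--Szemer\'edi bound. We write $N(J)$ for the set
of vertices having a neighbour in~$J$.

\begin{thm}\label{hall}
Let $r\ge2$, let $G$ be a graph whose order $n$ is divisible by $r$, and let
$S$ be a set of $n/r$ vertices. Suppose that every vertex outside $S$ has
degree at least $(1-1/r)n$ and that
\begin{equation}\label{hallcond}
|N(J)\setminus S|\ge(1-2/r)n+|J|
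\end{equation}
for every nonempty $J\subseteq S$. Then $G$ has a perfect $K_r$-packing in
which every copy of $K_r$ contains exactly one vertex of~$S$.
\end{thm}

For $r=2$ this is Hall's theorem (make $G-S$ complete). When $S$ is joined
to all other vertices, it is the Hajnal--Szemer\'edi theorem for $K_{r-1}$.
Proposition~\ref{hallsharp} shows that~(\ref{hallcond}) is best possible.

Theorem~\ref{hall} should be compared with a conjecture of Balogh,
Kostochka and Treglown~\cite{BKT}. This asserts that a perfect
$K_r$-packing exists whenever the degree sequence $d_1\le\dots\le d_n$
satisfies $d_i\ge(1-2/r)n+i$ for all $i<n/r$ and $d_{n/r+1}\ge(1-1/r)n$.
Treglown~\cite{Treg} proved it asymptotically and Li and Zhang~\cite{LZ}
recently proved the case $r=3$. In Theorem~\ref{hall} the increasing degree
bounds are replaced by an expansion condition, so that all $n/r$ vertices
of $S$ may have degree as small as $(1-2/r)n+1$. On the other hand,
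(\ref{hallcond}) ignores the edges inside $S$, and we do not settle the
conjecture.

Our second application is a local lemma for perfect packings. A
\emph{conflict} is a subgraph $C$ of $G$ with at least one edge and no
isolated vertices. Its \emph{rank} $\rho(C)$ is the number of edges in a
spanning forest of~$C$. A packing \emph{avoids} $C$ if it does not use all
the edges of~$C$.

\begin{thm}\label{local}
Let $r\ge2$ and $m\ge1$ be integers. Let $G$ be a graph whose order $n$ is
divisible by $r$ and for which $\delta(G)\ge(1-1/r)n+m-1$. Suppose that
$\cC$ is a set of conflicts such that every vertex $v$ satisfies
$$\sum_{C\in\cC:\ v\in V(C)}(8/m)^{\rho(C)}\le\frac12.$$
Then $G$ has a perfect $K_r$-packing which avoids every $C\in\cC$.
\end{thm}

The condition on $\cC$ involves neither $r$ nor~$n$. Here is a typical
consequence.

\begin{cor}\label{rainbow}
Let $r\ge2$ and let $G$ be an edge-coloured graph whose order $n$ is
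divisible by $r$ and in which no colour appears on more than $b$ edges. If
$\delta(G)\ge(1-1/r)n+12\sqrt{bn}$, then $G$ has a perfect $K_r$-packing
whose edges have distinct colours.
\end{cor}

Coulson, Keevash, Perarnau and Yepremyan~\cite{CKPY} proved this for fixed
$r$ and large $n$, with an error term $\varepsilon n$ and with $b/n$
sufficiently small in terms of $r$ and $\varepsilon$. (Their result also
covers other graphs and hypergraphs.)

The same method shows that perfect packings are numerous and that they
survive random deletions.

\begin{thm}\label{robust}
There is an absolute constant $K$ for which the following holds. Let
$r,k\ge2$ and $m\ge1$ be integers, and let $G$ be a graph of order $n=rk$
with $\delta(G)\ge(1-1/r)n+m-1$.
\begin{itemize}
\item[{\rm(i)}] $G$ has at least $(m^{r-1}/r)^{n/r}$ perfect
$K_r$-packings.
\item[{\rm(ii)}] Keep each copy of $K_r$ in $G$ independently with
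probability $\min\{1,Kr\log n/m^{r-1}\}$. Then with probability at least
$1/2$ the copies which are kept include a perfect $K_r$-packing.
\end{itemize}
\end{thm}

For fixed $r$ and $m$ linear in $n$, the probability in~(ii) has the optimal
order of magnitude, found by Johansson, Kahn and Vu~\cite{JKV} for
$G=K_n$. For fixed $r$ and large $n$, Pham, Sah, Sawhney and
Simkin~\cite{PSSS} obtained bounds of the optimal order even when
$\delta(G)=(1-1/r)n$. What is new in Theorem~\ref{robust} is that it holds
for all $r$ and $n$, with constants independent of both.

Finally, the edges of the complement of $G$ can be replaced by matroids.

\begin{thm}\label{matroid}
Let $V$ be a finite set and let $M_1,\dots,M_q$ be matroids which are
representable over $\C$, with ground sets $V_1,\dots,V_q\subseteq V$.
Suppose that $V_i$ is the union of $m_i$ independent sets of $M_i$ and that
$\sum_{i:\,v\in V_i}(m_i-1)<k$ for every $v\in V$. Then $V$ can be
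partitioned into $k$ sets, whose sizes differ by at most one, such that each
of them meets each $V_i$ in an independent set of~$M_i$.
\end{thm}

The Hajnal--Szemer\'edi theorem is the case when each $M_i$ consists of two
parallel elements.

\section{Notation and preliminaries}\label{prelim}

We identify the vertex set of a graph of order $n$ with
$[n]:=\{1,\dots,n\}$ and associate a variable $x_v$ with each vertex~$v$.
We write $\partial_v$ for the partial derivative with respect to $x_v$. The
symmetric group $S_n$ acts on polynomials by permuting the variables. In
particular, $(uv)f$ arises from $f$ by interchanging $x_u$ and $x_v$. Let
$W_k$ denote the space of all polynomials in $\Q[x_1,\dots,x_n]$ whose
degree in each variable is less than~$k$. Thus $\dim W_k=k^n$. Given a
partition $\cP$ of $[n]$ into classes $A_1,\dots,A_k$, let $f|_\cP$ be the
polynomial in $t_1,\dots,t_k$ obtained from $f$ by substituting $t_j$ for
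$x_v$ whenever $v\in A_j$.

We first discuss the hypotheses of Theorem~\ref{main}. Let $n=rk$ with
$r,k\ge2$. The values $t_j$ cannot be prescribed, as the polynomial
$\sum_vx_v-r\sum_jt_j$ shows. The assumption on the field cannot be dropped,
since $\sum_vx_v$ vanishes at every $k$-equitable point if the
characteristic divides~$r$. The next example deals with the degree bound.
The polynomials $f_u$ in its proof are well known in the theory of Dunkl
operators.

\begin{prop}\label{sharp}
Let $n=rk$ with $r,k\ge2$. There is a polynomial in $\Q[x_1,\dots,x_n]$
which has degree exactly $k$ in each of $x_1$ and $x_2$, has degree less
than $k$ in every other variable, and vanishes at all $k$-equitable points.
\end{prop}

\begin{proof}
Let $f_u$ be the coefficient of $z^k$ in the formal power series
$$(1+zx_u)^{-1}\prod_{v=1}^n(1+zx_v)^{1/r}.$$
At a $k$-equitable point this series is a product of $k-1$ factors of the
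form $1+zt_j$, and so $f_u$ vanishes there. Moreover, $f_u$ is homogeneous
of degree $k$. The coefficient of $x_v^k$ in $f_u$ is $\binom{1/r}{k}$ if
$v\ne u$ and $\binom{1/r-1}{k}$ if $v=u$. These two numbers differ by
$\binom{1/r-1}{k-1}\ne0$. So $f_1-f_2$ is as required.
\end{proof}

\begin{prop}\label{hallsharp}
Let $r\ge2$ and $1\le j<k$. There are a graph $G$ of order $rk$ with no
perfect $K_r$-packing and a set $S$ which satisfy the hypotheses of
Theorem~\ref{hall}, except that {\rm(\ref{hallcond})} fails by one for a
single set $J$, which has size~$j$.
\end{prop}

\begin{proof}
We describe the complement of $G$. It consists of $r-1$ disjoint cliques of
order $k$, one of which is $S$, a set $A$ of $k-j+1$ vertices which are
joined to all vertices of a fixed $j$-element set $J\subseteq S$, and a set
$B$ of $j-1$ isolated vertices. In $G$ every vertex outside $S$ has at most
$k-1$ non-neighbours. For nonempty $J'\subseteq S$, the set
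$N(J')\setminus S$ has size $(r-2)k+j-1$ if $J'\subseteq J$, and size
$(r-1)k$ otherwise. In a perfect $K_r$-packing of $G$, each copy of $K_r$
would meet each of the $r-1$ cliques exactly once, and so would have one
vertex in $A\cup B$. For the $j$ copies meeting $J$ this vertex would lie
in $B$, which is impossible.
\end{proof}

The remaining results of this section are needed only for the applications.
The first is the polynomial form of the GM-MDS conjecture of Dau, Song and
Yuen from coding theory. It was proved by Lovett~\cite{Lov} and
independently by Yildiz and Hassibi~\cite{YH}.

\begin{thm}[\cite{Lov,YH}]\label{gmmds}
Let $Z_1,\dots,Z_k\subseteq[N]$ be sets of size $k-1$ such that
$|\bigcap_{i\in J}Z_i|\le k-|J|$ for every nonempty $J\subseteq[k]$. Then
the $k$ polynomials $\prod_{u\in Z_i}(z-x_u)$ in the variable $z$ are
linearly independent over $\Q(x_1,\dots,x_N)$.
\end{thm}

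The second is the Kahn--Kalai conjecture, proved by Park and Pham.

\begin{thm}[\cite{PP}]\label{kk}
There is an absolute constant $K$ with the following property. Let $k\ge2$,
let $0<q<1$, and let $\cF$ be a family of $k$-element subsets of a finite
set $E$. Suppose that for every family $\cG$ of subsets of $E$ with
$\sum_{A\in\cG}q^{|A|}\le1/2$, some member of $\cF$ contains no member of
$\cG$. Keep each element of $E$ independently with probability
$\min\{1,Kq\log k\}$. Then the resulting set contains a member of $\cF$ with
probability at least $1/2$.
\end{thm}

The third is the local lemma for subspaces, due to Ambainis, Kempe and
Sattath. We repeat its short proof in the form we need. Let
$W=\bigotimes_{v\in[n]}U_v$ be a tensor product of nonzero
finite-dimensional vector spaces. A subspace of $W$ is \emph{supported on}
$A\subseteq[n]$ if it has the form $U\otimes\bigotimes_{v\notin A}U_v$ for
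some subspace $U$ of $\bigotimes_{v\in A}U_v$.

\begin{lemma}[\cite{AKS}]\label{qlll}
Let $\cC$ be a finite set. For each $C\in\cC$ let $Y_C\subseteq W$ be a
subspace of codimension $p_C\dim W$ which is supported on a set $V(C)$.
Suppose that there are numbers $0\le y_C<1$ such that
$$p_C\le y_C\prod_{C'\ne C:\ V(C')\cap V(C)\ne\emptyset}(1-y_{C'})$$
for all $C\in\cC$. Then $\bigcap_{C\in\cC}Y_C\ne\{0\}$.
\end{lemma}

\begin{proof}
For $\cS\subseteq\cC$ put $Y_\cS:=\bigcap_{C\in\cS}Y_C$, where
$Y_\emptyset:=W$. It suffices to show that
$\dim(Y_C\cap Y_\cS)\ge(1-y_C)\dim Y_\cS$ whenever $C\notin\cS$. We use
induction on $|\cS|$. Let $\cS'$ consist of those $C'\in\cS$ with
$V(C')\cap V(C)=\emptyset$. Then $Y_C$ and $Y_{\cS'}$ are supported on
disjoint sets, and so $Y_C\cap Y_{\cS'}$ has codimension exactly
$p_C\dim Y_{\cS'}$ in $Y_{\cS'}$. As $Y_\cS\subseteq Y_{\cS'}$, the
codimension of $Y_C\cap Y_\cS$ in $Y_\cS$ is at most
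$$p_C\dim Y_{\cS'}\le y_C\dim Y_{\cS'}\prod_{C'\in\cS\setminus\cS'}(1-y_{C'})
\le y_C\dim Y_\cS.$$
The last inequality follows by adding the members of $\cS\setminus\cS'$ to
$\cS'$ one at a time and applying the induction hypothesis at each step.
\end{proof}

\section{Overview of the proof}\label{overview}

The essential case of Theorem~\ref{main} is when $\F=\Q$ and $n=rk$ with
$r\ge2$. Suppose that there is a counterexample, and take one of minimum
total degree. We would like to differentiate it to obtain a smaller one.
Ordinary derivatives do not preserve the property of vanishing at all
$k$-equitable points. So we use instead the operators
\begin{equation}\label{dunkl}
D_vf:=\partial_vf-\frac1r\sum_{u\ne v}\frac{f-(uv)f}{x_v-x_u}
\qquad(v\in[n]).
\end{equation}
These are the operators introduced by Dunkl~\cite{D1}, with his parameter
$\kappa$ equal to $-1/r$. The second term compares $f$ with copies of itself
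in which two vertices have been interchanged. In particular, $D_vf_G$ is
usually not a graph polynomial, so even for the Hajnal--Szemer\'edi theorem
the argument needs the generality of Theorem~\ref{main}.

In Section~\ref{lower} we check that the $D_v$ preserve both the vanishing
property and the degree bound. So a minimal counterexample is
\emph{singular}, that is, it is annihilated by every $D_v$. Nonconstant
singular polynomials do exist: for $r=2$ the Vandermonde determinant is one.
But they have been classified by Dunkl~\cite{D2}, and this classification is
our main tool. Recall that the irreducible representations of $S_n$ over
$\Q$ are indexed by the partitions of the integer~$n$.

\begin{thm}[\cite{D2}]\label{singular}
Let $2\le r\le n$. Let $M\subseteq\Q[x_1,\dots,x_n]$ be an irreducible
$S_n$-module of homogeneous polynomials which are annihilated by all the
operators~{\rm(\ref{dunkl})}. Let $\tau_1\ge\dots\ge\tau_\ell\ge1$ be the
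partition of $n$ which indexes $M$. Then the following hold.
\begin{itemize}
\item[{\rm(i)}] Some polynomial in $M$ contains a monomial in which, for
each $i\in[\ell]$, exactly $\tau_i$ variables have the exponent
$\frac1r\sum_{j<i}(\tau_j+1)$.
\item[{\rm(ii)}] If $\ell\ge2$, then $\tau_2<r$.
\end{itemize}
\end{thm}

Part~(i) is the case $\kappa_0=-1/r$ of the last theorem in Section~2
of~\cite{D2}. Part~(ii) is the same case of the main result of that paper,
proved in its Sections~4 and~5. Neither uses any graph theory. In
Section~\ref{proofmain} we deduce that every nonconstant singular polynomial
has degree at least $k$ in some variable, which gives the desired
contradiction.

In the applications we multiply a polynomial of the form~(\ref{fG}) by a
second polynomial which vanishes on all unwanted packings. For
Theorem~\ref{hall} this is a determinant. For Theorems~\ref{local}
and~\ref{robust} we find it by counting dimensions.

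\section{Lowering the degree}\label{lower}

Throughout this section $n=rk$ with $r\ge2$. Call a partition of $[n]$
\emph{balanced} if it has $k$ classes of size $r$. Let $I$ be the set of all
$f\in\Q[x_1,\dots,x_n]$ such that $f|_\cP=0$ for every balanced partition
$\cP$. A polynomial in $t_1,\dots,t_k$ which vanishes whenever the $t_j$ are
distinct rationals is zero. So $I$ is also the set of polynomials vanishing
at all $k$-equitable points of $\Q^n$.

Part~(ii) of the next lemma is known from the representation theory of
rational Cherednik algebras, see Etingof and Stoica~\cite{ES} and
Feigin~\cite{Fei}. We give the proof, since it explains the factor $1/r$
in~(\ref{dunkl}).

\begin{lemma}\label{invariant}
Let $v\in[n]$.
\begin{itemize}
\item[{\rm(i)}] If $f\in W_k$, then $D_vf\in W_k$. If $f$ is homogeneous of
degree $d$, then $D_vf$ is zero or homogeneous of degree $d-1$.
\item[{\rm(ii)}] If $f\in I$, then $D_vf\in I$.
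\end{itemize}
\end{lemma}

\begin{proof}
It is enough to check (i) for monomials. If $a>b$ then
$$\frac{x_v^ax_u^b-x_v^bx_u^a}{x_v-x_u}=\sum_{i=b}^{a-1}x_v^ix_u^{a+b-1-i}.$$
The case $a<b$ is the same up to sign, and for $a=b$ the quotient is zero.
So each term of~(\ref{dunkl}) lowers the total degree by one and does not
increase the largest exponent.

To prove (ii), let $x$ be a $k$-equitable point. Let $\cP$ be the
corresponding balanced partition and let $A_j$ be the class which contains
$v$. For $u\neq v$ let $g_u$ be the polynomial defined by
\begin{equation}\label{gu}
f-(uv)f=(x_v-x_u)g_u.
\end{equation}
Both $f$ and $(uv)f$ vanish at $x$, because interchanging two coordinates of
$x$ gives another $k$-equitable point. If $u\notin A_j$ then $x_u\ne x_v$,
and so $g_u(x)=0$. If $u\in A_j\setminus\{v\}$, then we differentiate
(\ref{gu}) with respect to $x_v$ and use $x_u=x_v$ to obtain
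$g_u(x)=\partial_vf(x)-\partial_uf(x)$. Since $|A_j|=r$, it follows that
$$D_vf(x)=\partial_vf(x)-\frac1r\sum_{u\in A_j}
\bigl(\partial_vf(x)-\partial_uf(x)\bigr)
=\frac1r\sum_{u\in A_j}\partial_uf(x).$$
By the chain rule, the last sum is a value of the derivative of $f|_\cP$
with respect to $t_j$. As $f|_\cP=0$, we conclude that $D_vf(x)=0$.
\end{proof}

\begin{lemma}\label{module}
If $I\cap W_k\ne\{0\}$, then $W_k$ contains an irreducible $S_n$-module of
singular polynomials which are homogeneous of some degree $d\ge1$.
\end{lemma}

\begin{proof}
The substitution $f\mapsto f|_\cP$ respects the grading by total degree. So
the homogeneous components of a member of $I\cap W_k$ also lie in
$I\cap W_k$. Let $d$ be the least degree of a nonzero homogeneous member of
$I\cap W_k$, and let $M'$ be the homogeneous part of $I\cap W_k$ of
degree~$d$. Since $I$ contains no nonzero constant, $d\ge1$. By
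Lemma~\ref{invariant} and the minimality of $d$, every member of $M'$ is
singular. Both $I$ and $W_k$ are invariant under $S_n$. So $M'$ is a nonzero
finite-dimensional $S_n$-module, and any irreducible submodule of it is as
required.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

We begin with two reductions. Write $f=\sum_ib_if_i$, where the $b_i\in\F$
are linearly independent over $\Q$ and the $f_i$ are nonzero members of
$W_k$. If $x\in\Q^n$ and $f_1(x)\ne0$, then $f(x)\ne0$. So we may assume
that $\F=\Q$.

Next put $r:=\lceil n/k\rceil$ and $p:=rk-n$, so that $0\le p<k$. Add $p$
new variables and multiply $f$ by $\prod_{n<u<v\le n+p}(x_u-x_v)$. The
product is nonzero and still has degree less than $k$ in each variable. At a
$k$-equitable point where it does not vanish, the $p$ new coordinates are
distinct. Deleting them leaves a $k$-equitable point where $f$ does not
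vanish. So we may assume that $n=rk$.

If $r=1$, we only need a point with distinct coordinates at which $f$ is
nonzero, and this exists as $\Q$ is infinite. So let $r\ge2$, and suppose
for a contradiction that $f\in I$. Let $M\subseteq W_k$ be the module given
by Lemma~\ref{module} and let $\tau_1\ge\dots\ge\tau_\ell$ be the
corresponding partition of~$n$. Consider the monomial provided by
Theorem~\ref{singular}(i). If $\ell=1$, then all its exponents are zero,
which contradicts $d\ge1$. So $\ell\ge2$, and Theorem~\ref{singular}(ii)
gives $\tau_\ell\le\tau_2<r$. Therefore the largest exponent in this monomial
is
$$\frac1r\sum_{j<\ell}(\tau_j+1)=\frac{n-\tau_\ell+\ell-1}{r}
>\frac{n-r}{r}=k-1.$$
This contradicts $M\subseteq W_k$ and proves Theorem~\ref{main}.\qed

\section{Proofs of the applications}\label{apps}

\begin{proof}[Proof of Theorem~\ref{hall}]
Put $k:=n/r$, write $S=\{s_1,\dots,s_k\}$ and let $U:=V(G)\setminus S$. Let
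$Z_i'$ be the set of non-neighbours of $s_i$ in $U$. As $|U|=(r-1)k$,
condition~(\ref{hallcond}) says that $|\bigcap_{i\in J}Z'_i|\le k-|J|$ for
every nonempty $J\subseteq[k]$. In particular $|Z_i'|\le k-1$. Enlarge each
$Z_i'$ to a set $Z_i$ of size $k-1$ by adding new elements, different ones
for different $i$. This does not change the intersection of two or more of
the sets, so the $Z_i$ satisfy the hypothesis of Theorem~\ref{gmmds}.

Let $p_i(z):=\prod_{u\in Z_i}(z-x_u)$, and let $Q$ be the determinant of the
$k\times k$ matrix whose $i$th row lists the coefficients of
$1,z,\dots,z^{k-1}$ in $p_i$. By Theorem~\ref{gmmds}, $Q$ is a nonzero
polynomial. Substitute rational numbers for the variables belonging to the
new elements in such a way that $Q$ remains nonzero.

Let $u\in U$. The entries of the $i$th row have degree at most one in $x_u$,
and they involve $x_u$ only if $u\in Z_i'$. So the degree of $Q$ in $x_u$ is
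at most the number of non-neighbours of $u$ in $S$. Hence the degree of
$Qf_{G-S}$ in $x_u$ is at most $n-1-d_G(u)\le k-1$. By Theorem~\ref{main},
there is a $k$-equitable point $x\in\Q^U$ at which $Qf_{G-S}$ is nonzero.
Let $t_1,\dots,t_k$ be its values and put $A_j:=\{u\in U:x_u=t_j\}$. Since
$f_{G-S}(x)\ne0$, each $A_j$ spans a copy of $K_{r-1}$. Moreover, at the
point $x$ we have
$$\det\bigl(p_i(t_j)\bigr)_{i,j\in[k]}=Q(x)\prod_{i<j}(t_j-t_i)\ne0.$$
So there is a permutation $\pi$ of $[k]$ such that $p_i(t_{\pi(i)})\ne0$ for
all~$i$. This implies that $A_{\pi(i)}\cap Z_i'=\emptyset$. Thus the sets
$A_{\pi(i)}\cup\{s_i\}$ form the required packing.
\end{proof}

In Theorems~\ref{local} and~\ref{robust} we have $n=rk$ and
$\delta(G)\ge n-k+m-1$. We identify a perfect $K_r$-packing with the
corresponding partition of $[n]$. We regard $W_m$ as a tensor product of $n$
spaces of dimension $m$, one for each variable. Given a conflict $C$, let
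$Y_C$ be the space of all $g\in W_m$ which become zero when the variables
within each component of $C$ are identified. Note that $Y_C$ is supported on
$V(C)$.

\begin{lemma}\label{dimension}
Suppose that $|V(G)|=n=rk$ and $\delta(G)\ge n-k+m-1$.
\begin{itemize}
\item[{\rm(i)}] For every nonzero $g\in W_m$ there is a perfect
$K_r$-packing $\cP$ in $G$ with $g|_\cP\ne0$. This packing avoids every
conflict $C$ for which $g\in Y_C$.
\item[{\rm(ii)}] If the components of a conflict $C$ have orders
$c_1,\dots,c_h$, then the codimension of $Y_C$ in $W_m$ is at most
$m^n\prod_{i=1}^hc_im^{1-c_i}$, which is at most $m^n(2/m)^{\rho(C)}$.
\end{itemize}
\end{lemma}

\begin{proof}
The polynomial $gf_G$ is nonzero and has degree at most $(m-1)+(k-m)=k-1$ in
each variable. By Theorem~\ref{main} it is nonzero at some $k$-equitable
point. The corresponding partition $\cP$ is a perfect $K_r$-packing with
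$g|_\cP\ne0$. If $\cP$ uses all the edges of $C$, then each component of $C$
lies within a class of $\cP$, and so $g\notin Y_C$. This proves~(i).

After the identification, the variable belonging to the $i$th component of
$C$ has degree at most $c_i(m-1)<c_im$. So $Y_C$ is the kernel of a linear
map to a space of dimension at most $m^{n-|V(C)|}\prod_ic_im$. This gives the
first bound in~(ii). The second follows since $c_i\le2^{c_i-1}$ and
$\rho(C)=\sum_i(c_i-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Put $y_C:=(8/m)^{\rho(C)}$ for each $C\in\cC$. By assumption $y_C\le1/2$. As
$C$ has no isolated vertices, $|V(C)|\le2\rho(C)$. Hence
$$\prod_{C':\ V(C')\cap V(C)\ne\emptyset}(1-y_{C'})
\ge\prod_{v\in V(C)}\Bigl(1-\sum_{C':\ v\in V(C')}y_{C'}\Bigr)
\ge2^{-|V(C)|}\ge4^{-\rho(C)}.$$
Since $4^{-\rho(C)}y_C=(2/m)^{\rho(C)}$, Lemma~\ref{dimension}(ii) shows that
the spaces $Y_C$ satisfy the hypothesis of Lemma~\ref{qlll}. So there is a
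nonzero $g\in W_m$ which lies in all of them. Now apply
Lemma~\ref{dimension}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rainbow}]
Let $\cC$ consist of the subgraphs formed by two edges of the same colour.
Each of them has rank two, and each vertex lies in at most $bn$ of them. Put
$m:=\delta(G)-(1-1/r)n+1$. Then $m\ge12\sqrt{bn}$, and so
$bn(8/m)^2\le64/144<1/2$. Thus Theorem~\ref{local} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{robust}]
Consider the linear map which sends $g\in W_m$ to the list of all
polynomials $g|_\cP$, where $\cP$ runs over the perfect $K_r$-packings
in~$G$. By Lemma~\ref{dimension}(i) this map is injective. Each $g|_\cP$ has
degree less than $rm$ in each of its $k$ variables, and so lies in a space of
dimension $(rm)^k$. Hence there are at least $m^n/(rm)^k=(m^{r-1}/r)^k$
perfect $K_r$-packings. This proves~(i).

For (ii), let $K\ge2$ be a constant for which Theorem~\ref{kk} holds, and put
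$q:=r/m^{r-1}$. If $q\ge1$, then every copy of $K_r$ is kept, and a perfect
packing exists by~(i). So suppose that $q<1$. Let $E$ be the set of copies of
$K_r$ in $G$ and let $\cF$ be the family of perfect $K_r$-packings. It
suffices to verify the hypothesis of Theorem~\ref{kk}.

Let $\cG$ be a family of subsets of $E$ with $\sum_{A\in\cG}q^{|A|}\le1/2$.
Then $\emptyset\notin\cG$. We may assume that each $A\in\cG$ consists of
disjoint copies of $K_r$, as otherwise $A$ lies in no member of $\cF$. The
union of the copies in $A$ is then a conflict $C(A)$ with $|A|$ components of
order $r$. By Lemma~\ref{dimension}(ii), the codimension of $Y_{C(A)}$ is at
most $q^{|A|}m^n$. These codimensions add up to at most $m^n/2$, so some
nonzero $g\in W_m$ lies in every $Y_{C(A)}$. Lemma~\ref{dimension}(i) now
gives a perfect $K_r$-packing which contains no member of~$\cG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matroid}]
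Fix $i$ and represent $M_i$ by vectors $a_v\in\C^d$, where $v\in V_i$. Let
$B_i$ be the matrix whose rows are the vectors
$(a_v,\,x_va_v,\,\dots,\,x_v^{m_i-1}a_v)$ for $v\in V_i$. Partition $V_i$ into
$m_i$ independent sets, and put $x_v=j$ for all $v$ in the $j$th set. The
vectors $(1,j,\dots,j^{m_i-1})$ with $j\in[m_i]$ form a basis of $\C^{m_i}$,
so at this point the rows of $B_i$ are linearly independent. Hence some
$|V_i|\times|V_i|$ minor $g_i$ of $B_i$ is a nonzero polynomial. It involves
only the variables $x_v$ with $v\in V_i$, and its degree in each of them is
at most $m_i-1$. If a point $x$ is constant on a dependent set of $M_i$, then
the corresponding rows of $B_i$ are linearly dependent, and so $g_i(x)=0$.

The product $g_1\cdots g_q$ is nonzero and has degree less than $k$ in each
variable. By Theorem~\ref{main} it is nonzero at some $k$-equitable point
$x$, with values $t_1,\dots,t_k$ say. The sets $\{v\in V:x_v=t_j\}$ form the
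required partition.
\end{proof}

\end{document}
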